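\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\Z}{\mathcal Z}
\newcommand{\G}{\mathcal G}
\newcommand{\s}{\mathfrak s}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\cover}{\mathsf{cover}}
\newcommand{\pack}{\mathsf{pack}}
\newcommand{\hpack}{\tfrac12\text{-}\mathsf{pack}}
\newcommand{\sobs}{\mathsf{sobs}}
\newcommand{\ins}{\mathsf{ins}}
\setlist{itemsep=1pt,topsep=3pt}

\title{Polynomial Erd\H{o}s-P\'osa Dualities for Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Confirming a conjecture of Thomas, Liu proved that the minor models of any graph $H$ have the half-integral Erd\H{o}s-P\'osa property. Paul, Protopapas, Thilikos, and Wiederrecht bounded the gap by an exponential function. They also determined the minor-closed classes in which the integral property holds, first for Kuratowski-connected shallow-vortex minors and then for all $H$.

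We prove that all these dualities have a \emph{polynomial} gap, whose degree is an absolute constant $\kappa$. For every $H$, a graph with no half-integral packing of $k$ $H$-minors can be made $H$-minor-free by deleting $O_H(k^\kappa)$ vertices. In every minor-closed class in which $H$ has the Erd\H{o}s-P\'osa property, it has it with gap $O(k^\kappa)$. For Kuratowski-connected shallow-vortex minors the gap is also polynomial in the order of the excluded Dyck grids, which answers a question of the same authors.
\end{abstract}

\section{Introduction}

Erd\H{o}s and P\'osa \cite{EP} showed in 1965 that a graph without $k$ disjoint cycles becomes a forest after the deletion of $O(k\log k)$ vertices. Robertson and Seymour \cite{GM5} proved that such a duality between packing and covering holds for the minor models of a graph $H$ exactly when $H$ is planar. In that case the gap is again $O_H(k\log k)$, by a theorem of Cames van Batenburg, Huynh, Joret, and Raymond \cite{CHJR}. For non-planar $H$ a duality can be recovered in two ways.

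\paragraph{Half-integral packings.}
One may allow each vertex to be used twice. Thomas conjectured that this restores the duality for every $H$, and Liu \cite{Liu} proved it, without an explicit gap.

\paragraph{Restricting the host graph.}
One may instead keep the packing integral and confine the host graph to a minor-closed class. Paul, Protopapas, Thilikos, and Wiederrecht \cite{Del} characterized the classes for which this works when $H$ is a Kuratowski-connected shallow-vortex minor: certain grids on surfaces, the Dyck grids, must be excluded. If those of order $t$ are excluded, their gap is $2^{\mathsf{poly}(t)+O(k)}$, and they ask whether it can be made polynomial in $k$ and $t$. In \cite{Obs} they extended the characterization to all $H$ and obtained the half-integral gap $2^{k^{O_H(1)}}$. To our knowledge this is the best general bound so far.

\paragraph{Our contribution.}
We replace these exponential gaps by polynomials. Two ingredients of the earlier proofs have recently received polynomial bounds, namely the Local Structure Theorem \cite{GSW} and the Homogeneous Wall Lemma \cite{Hom}. A third one, the linkage theorem, is exponential even for planar graphs (see \cite{CGKTW}). Our main task is therefore to build $k$ models without applying the linkage theorem to a number of paths that grows with $k$.

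\subsection{Notation and definitions}

Throughout, $\Z$ is a finite non-empty set of non-null graphs. An \emph{$H$-host} is a subgraph with an $H$-minor. A \emph{$\Z$-packing} is a family of disjoint $H$-hosts for some $H\in\Z$. In a \emph{half-integral} $\Z$-packing each vertex may lie in two of the hosts. A \emph{$\Z$-cover} is a vertex set meeting every $H$-host for every $H\in\Z$. The optimal sizes are denoted by $\pack_\Z(G)$, $\hpack_\Z(G)$, and $\cover_\Z(G)$. None of them increases under taking minors. The set $\Z$ has the \emph{Erd\H{o}s-P\'osa property} in a class $\G$ if $\cover_\Z$ is bounded on $\G$ by a function of $\pack_\Z$. We write $k\cdot H$ for $k$ disjoint copies of $H$.

The following notation from \cite{Del} is needed only for Theorem~\ref{thm:dyck}. The family $\mathbb H^-$ consists of the minor antichains whose members are all non-planar and Kuratowski-connected, and at least one of whose members is a shallow-vortex minor. Examples are $\{K_5,K_{3,3}\}$, $\{K_7\}$, and the Petersen family. We denote by $\mathbb S_\Z$ the set of surfaces in which no member of $\Z$ embeds. The set $\sobs(\mathbb S_\Z)$ consists of the surfaces outside $\mathbb S_\Z$ that are minimal with respect to adding handles and cross-caps. The \emph{Dyck grid} $\mathscr D^\Sigma_t$ embeds in $\Sigma$ and has $O_\Sigma(t^2)$ vertices and edges. Every graph embeddable in $\Sigma$ is a minor of $\mathscr D^\Sigma_t$ for some $t$ (Gavoille and Hilaire, see \cite{Del}). We use these notions only through the facts just listed and the main theorem of \cite{Del}.

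\begin{proposition}[\cite{Del}]\label{prop:del}
A set $\Z\in\mathbb H^-$ has the Erd\H{o}s-P\'osa property in a minor-closed class $\G$ if and only if, for each $\Sigma\in\sobs(\mathbb S_\Z)$, some $\mathscr D^\Sigma_t$ is not in $\G$.
\end{proposition}

\subsection{Our results}

There is an absolute constant $\kappa$ for which the following three theorems hold.

\begin{theorem}\label{thm:half}
For every $\Z$ there is a constant $c$ such that $\cover_\Z(G)\le c\cdot\big(\hpack_\Z(G)\big)^\kappa$ for every graph $G$.
\end{theorem}

\begin{theorem}\label{thm:int}
If $\Z$ has the Erd\H{o}s-P\'osa property in a minor-closed class $\G$, then there is a constant $c$ such that $\cover_\Z(G)\le c\cdot\big(\pack_\Z(G)\big)^\kappa$ for every $G\in\G$.
\end{theorem}

\begin{theorem}\label{thm:dyck}
For every $\Z\in\mathbb H^-$ there is a constant $c$ such that, for all $k,t\ge1$, every graph has one of the following:
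\begin{itemize}
\item a $\mathscr D^\Sigma_t$-minor for some $\Sigma\in\sobs(\mathbb S_\Z)$,
\item a $\Z$-packing of size $k$, or
\item a $\Z$-cover of size at most $c(k+t)^\kappa$.
\end{itemize}
\end{theorem}

Theorems~\ref{thm:half} and~\ref{thm:int} make no assumption on $\Z$; its members need not even be connected. In particular, Theorem~\ref{thm:half} applies to the obstructions of any proper minor-closed class, such as the planar, the linkless, or the knotless graphs.

The exponent $\kappa$ is large and we do not optimize it. Unlike \cite{Del,Obs}, we give no algorithms, and our constants $c$ are not explicit, since they come from a well-quasi-ordering argument.

\subsection{Outline of the proof}

\paragraph{Schemes.}
We describe a model of $H$ by a \emph{scheme}: a surface with holes, and a word of small rooted graphs, the \emph{letters}, along each hole. Schemes play the role of the walloids of \cite{Obs}. Our structure theorem says that a graph with no small cover contains everything of bounded complexity that can be drawn over one of finitely many schemes, with every letter repeated many times. The three theorems then become statements about drawings.

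\paragraph{Cutting the vortices.}
We start from the decomposition of \cite{GSW} and delete short curves until the vortices are far apart. Each type of flap is then either confined to the vicinity of the vortices or available at many distant places. For related treatments of flap types see \cite{Obs,Index,Hom}. Next we cut each vortex into sectors, by a greedy choice of intervals as in \cite{Kill,Del}. After this, every short word that still occurs along the sectors also occurs with all its letters repeated many times.

\paragraph{Short words suffice.}
A model that survives these cuts is rerouted by the linkage theorem, which is applied to this one model only. It then leaves a letter of bounded size in each sector. However, the number of sectors grows with $k$, and cutting again for longer words would create more sectors. We break this circle with Higman's lemma, which shows that a bounded number of the letters is enough to rebuild $H$.

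\paragraph{Routing.}
The repeated letters are finally joined up by a routing lemma for surfaces with polynomial bounds.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the results we cite and defines schemes. Section~\ref{sec:tools} proves the routing and packing lemmata. Sections~\ref{sec:local} and~\ref{sec:global} contain the local and the global structure theorem. The main theorems are derived in Section~\ref{sec:main}, and Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic concepts}

Graphs are finite and simple unless they are called multigraphs. Drawings have no crossings, and curves are piecewise linear. The boundary components of a surface are its \emph{cuffs}. A curve is \emph{normal} for a drawn graph if it meets the drawing only in vertices.

We use the planar form of Menger's theorem. For a graph drawn in an annulus, the maximum number of disjoint paths between the cuffs equals the minimum number of vertices on a normal simple closed curve separating the cuffs. The same holds in a rectangle, for paths from bottom to top and normal arcs from left to right. For standard facts on surfaces we refer to \cite{MT}.

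\paragraph{Walls.}
If $W$ is a wall of order $r$ in $G$ and $|S|<r$, then exactly one component of $G-S$ contains a row of $W$. We call it the \emph{$W$-component}.

\paragraph{$\Sigma$-decompositions.}
A \emph{$\Sigma$-decomposition} of $G$ places some vertices, the \emph{nodes}, at points of a closed surface $\Sigma$. It also has a finite family of closed disks, the \emph{cells}, which meet only in nodes and have no nodes in their interiors. Each cell $c$ carries a subgraph $\sigma(c)$ that contains the set $\tilde c$ of nodes on $c$. These subgraphs are edge-disjoint, have union $G$, and meet only in common nodes. We call $\sigma(c)-\tilde c$ the \emph{interior} of $c$.

Cells with more than three nodes are \emph{vortices}. A vortex has \emph{adhesion} at most $d$ if $\sigma(c)$ has a path decomposition of adhesion at most $d$ with one bag for each node, in their cyclic order, each bag containing its node.

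\subsection{Results from the literature}

The first result is the Local Structure Theorem with the bounds of Gorsky, Seweryn, and Wiederrecht. In their statement the vortices have bounded depth and lie in disjoint nests, and $W'$ is flat. Bounded depth gives bounded adhesion \cite{GM9}.

\begin{proposition}[{\cite[Section 15]{GSW}}]\label{prop:lst}
There is a polynomial $f$ with the following property. Let $G$ be $K_t$-minor-free and let $W$ be a wall in $G$ of order at least $f(t+r)$. Then there are a set $A$ of at most $f(t)$ vertices, a decomposition of $G-A$ in a surface of Euler genus at most $f(t)$, and a wall $W'$ of order $r$ in $G-A$ such that
\begin{itemize}
\item there are at most $f(t)$ vortices, they are pairwise disjoint, and each has adhesion at most $f(t)$;
\item $W'$ is disjoint from the vortices, and no cycle of $W'$ lies in one cell;
\item if $|S|<r$, then the $W'$-component of $G-S$ is its $W$-component.
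\end{itemize}
\end{proposition}

\begin{proposition}[\cite{TW}]\label{prop:wall}
There is a constant $c$ with the following property. Let $\eta\ge cr^{20}$ and $Y\subseteq V(G)$. Suppose that whenever $|S|\le\eta$, some component of $G-S$ contains more than two thirds of $Y$. Then $G$ has a wall $W$ of order $r$ such that whenever $|S|<r$, the set $S$ and the $W$-component of $G-S$ together contain more than two thirds of $Y$.
\end{proposition}

A \emph{linkage} is a family of disjoint paths. It is \emph{vital} if it spans the graph and no other linkage joins the same pairs of ends.

\begin{proposition}[\cite{GM21}]\label{prop:vital}
The treewidth of a graph with a vital linkage is bounded by a function of the number of paths of the linkage.
\end{proposition}

A \emph{chord} of a surface is an arc that meets the boundary exactly in its ends. The hypothesis of the next result implies the cut condition of \cite{GM6}.

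\begin{proposition}[\cite{GM6}]\label{prop:disk}
Let $\Gamma$ be drawn in a disk, meeting the boundary only in vertices. Let some boundary vertices, the \emph{ports}, be grouped into pairs that can be joined by disjoint chords. Suppose that for every normal chord with $q$ vertices in its interior, one of the two open boundary arcs between its ends contains at most $q$ ports. Then the pairs are joined by disjoint paths of $\Gamma$.
\end{proposition}

\begin{proposition}[\cite{MSTW}]\label{prop:untangle}
Let $\mathcal A$ and $\mathcal B$ each be a family of disjoint chords of a compact surface. There is a self-homeomorphism $\varphi$ that fixes the boundary pointwise and for which $\varphi(\mathcal A)$ and $\mathcal B$ have $O((|\mathcal A|+|\mathcal B|)^4)$ crossings. The constant is absolute.
\end{proposition}

An \emph{apex graph} is a graph that becomes planar after deleting one vertex.

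\begin{proposition}[see {\cite[Lemma B.1]{CLPP}}]\label{prop:apex}
For every surface $\Sigma$ and every $a$, some apex graph is not a minor of any graph obtained from a graph drawn in $\Sigma$ by attaching at most $a$ vortices with bags of size at most $a$.
\end{proposition}

\subsection{Schemes}

A \emph{letter} is a non-null graph with a sequence of distinct vertices, its \emph{roots}. The sequence may be empty. A \emph{word} is a non-empty finite sequence of letters. A \emph{scheme} $\s$ consists of a closed connected surface, oriented if it is orientable, and a finite list of words.

Remove from the surface one open disk for each word, so that the resulting cuffs are disjoint. On the cuff of a word, reserve disjoint arcs for its letters, in order. We call these arcs \emph{stretches}. Place the roots of each letter on its stretch, again in order. On an oriented surface all these orders follow the positive direction.

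A \emph{picture} over $\s$ is a graph drawn in the resulting surface that meets the cuffs only in vertices, all of which are roots. The union of a picture with disjoint copies of all the letters, glued at the roots, is a graph \emph{pictured} over $\s$. Its \emph{detail} is the number of vertices and edges of the picture. The scheme $\s^m$ arises from $\s$ by replacing each letter by $m$ consecutive repeats. We say that
\begin{itemize}
\item $\s$ \emph{supports} $H$ if some graph pictured over $\s$ has an $H$-minor, and
\item $G$ is \emph{$m$-rich} for $\s$ if every graph of detail at most $m$ pictured over $\s^m$ is a minor of $G$.
\end{itemize}
An $m$-rich graph is $m'$-rich for every $m'\le m$.

A \emph{system} $\s$ is a finite list of schemes together with a possibly null graph $K$, its \emph{loose part}. A graph is pictured over $\s^m$ if it is the disjoint union of $m\cdot K$ and one graph pictured over the $m$-th power of each scheme in the list. Details are added. Supporting and richness are defined as before.

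\begin{lemma}\label{lem:higman}
For every graph $H$ and finite set $\mathbb A$ of letters there are an integer $L\ge 1$ and a finite set $\Sch$ of schemes supporting $H$ such that every scheme $\s$ with letters in $\mathbb A$ that supports $H$ satisfies the following.
\begin{enumerate}[label=(\roman*)]
\item One can delete all but at most $L$ of its letters so that it still supports $H$.
\item Every graph that is $m$-rich for $\s$ is $m$-rich for a member of $\Sch$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\s_0\le\s$ if both surfaces are orientable or both are not, the Euler genus of $\s_0$ is at most that of $\s$, and the words of $\s_0$ are subsequences of distinct words of $\s$. Then every picture over $\s_0^m$ is a picture over $\s^m$, because extra holes, handles, and cross-caps can be put into a face. Two applications of Higman's lemma \cite{Hig} show that $\le$ is a well-quasi-order on the schemes with letters in $\mathbb A$. Let $\Sch$ be the finite set of minimal schemes supporting $H$, and let $L$ bound their numbers of letters. Given $\s$, take $\s_0\le \s$ in $\Sch$. This gives (ii). For (i), keep only the letters of $\s$ onto which those of $\s_0$ are mapped.
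\end{proof}

Proposition~\ref{prop:apex} has the following consequence.

\begin{observation}\label{obs:fill}
Let $\s$ be a scheme, and take any graph pictured over any $\s^m$. Turn each letter into a clique, and add for each cuff a vertex adjacent to all vertices of its letters. The result excludes as a minor an apex graph that depends only on $\s$.
\end{observation}

\section{Preliminary results}\label{sec:tools}

This section contains two lemmata on routing, used in Section~\ref{sec:local}, and two on packing, used in Section~\ref{sec:main}.

\subsection{The routing lemma}

The following is a version with polynomial bounds of the theorem of Robertson and Seymour on disjoint paths in a surface \cite{GM7}. We follow their strategy of cutting the surface open along a shortest system of curves. A polynomial bound for unrooted minors appears in \cite{GSW}.

\begin{lemma}\label{lem:route}
There is an increasing polynomial $u_0$ with the following property. Let $\Sigma$ be a compact connected surface of Euler genus $g$ with $b\ge2$ cuffs, let $n\geq 1$, and let $u\ge u_0(n+g+b)$. Let $\Gamma$ be drawn in $\Sigma$, meeting $\partial\Sigma$ only in vertices, and suppose that:
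\begin{enumerate}[label=\textup{(R\arabic*)}]
\item every normal simple closed curve with fewer than $u$ vertices bounds a disk;
\item every normal chord $J$ with fewer than $u$ vertices cuts off a disk $\Delta$ such that the interior of the arc $\Delta\cap\partial\Sigma$ has no more vertices than the interior of $J$.
\end{enumerate}
Then one can choose $n$ vertices on each cuff, called \emph{terminals}, with the following property. For any at most $n$ disjoint chords between terminals, $\Gamma$ has disjoint paths with the same ends that are internally disjoint from $\partial\Sigma$.
\end{lemma}

\begin{proof}
Let $E=3(g+b)$, and let $P$ be the bound of Proposition~\ref{prop:untangle} for $n+E$ chords. Put $q_0=2EP+2n$ and $\ell=(E+3)(q_0+1)+1$. We require $u>E(2\ell+P+n+3)+1$.

A \emph{cut graph} is a graph drawn in $\Sigma$ that contains $\partial\Sigma$, meets $\Gamma$ only in vertices of $\Gamma$, and has an open disk as its complement. To obtain one, take a graph with the first two properties whose faces are disks, and delete edges between distinct faces. Choose a cut graph $N$ that passes through as few vertices of $\Gamma$ as possible. Prune its leaves and suppress its vertices of degree two. By Euler's formula, $N$ has at most $E$ edges.

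An edge of $N$ is \emph{inner} if it is not contained in $\partial\Sigma$. It is \emph{long} if its interior contains at least $2\ell+P+n+2$ vertices of $\Gamma$. On each long edge we fix $P+n$ \emph{central} vertices that have more than $\ell$ of these vertices on either side. By (R1) each cuff has at least $u$ vertices, so it contains a long edge. We take $n$ central vertices of that edge as the terminals of the cuff.

\smallskip\noindent\emph{Reduction to a disk.}
The vertices of $N$ and its short inner edges form a forest, each tree of which meets $\partial\Sigma$ at most once. Otherwise they would contain a closed curve or a chord that separates $\Sigma$, by (R1) or (R2), whereas $\Sigma-N$ is connected. Given the chords between terminals, move them off a regular neighbourhood of this forest by an isotopy, and apply Proposition~\ref{prop:untangle} in the complement of the neighbourhood. The chords now meet the inner edges of $N$ in at most $P$ crossings, all on long edges. Slide the crossings to distinct central vertices.

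Cut $\Sigma$ open along $N$ to obtain a disk. The ports are the ends of the given chords and the two copies of each crossing vertex, so there are at most $q_0$ ports. Split every other boundary vertex into vertices of degree one. The pieces of the chords pair up the ports. Disjoint paths joining these pairs glue together to give the required paths. So it remains to check the hypothesis of Proposition~\ref{prop:disk}.

\smallskip\noindent\emph{The cut condition.}
Let $Q$ be a normal chord of the disk with $q$ vertices in its interior. We may assume $q<q_0$. Regard $Q$ as a curve in $\Sigma$. The graph $N'=N\cup Q$ has at most $E+3$ edges and two faces $U_1,U_2$. Call an inner edge of $N'$ \emph{mixed} if it has $U_1$ on one side and $U_2$ on the other. Deleting a mixed edge from $N'$ leaves a cut graph. By the choice of $N$, each mixed edge therefore has at most $q$ vertices of $\Gamma$ in its interior.

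Every vertex of $N'$ outside $\partial\Sigma$ is incident with an even number of ends of mixed edges. Hence the mixed edge $Q$ lies on a simple closed curve or a chord $J$ that consists of mixed edges. This $J$ has at most $\ell$ vertices of $\Gamma$, so it cuts off a disk $\Delta$ as in (R1) or (R2). The faces $U_1$ and $U_2$ lie on different sides of $J$, say $U_1\subseteq\Delta$. Since $U_1$ is connected and $N'$ has no leaves, $U_1$ is the whole interior of $\Delta$. Thus the rest of $\partial\Delta$, apart from $Q$, is one of the two boundary arcs between the ends of $Q$. Call it $I$.

Suppose that the interior of $I$ contains a port, lying on the long edge $e$ of $N$. Let $I'$ be the maximal segment of $I$ along $e$ that contains this port. Then $I'$ is a mixed edge or a part of $\Delta\cap\partial\Sigma$. In both cases it has at most $\ell$ vertices in its interior. Since the port is central, $I'$ reaches neither end of $e$. So both ends of $I'$ are ends of $Q$, and $I=I'$. If $e$ is inner, then $I$ is mixed. Otherwise $J=Q$ and (R2) applies. Either way the interior of $I$ contains at most $q$ ports.
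\end{proof}

\subsection{Rerouting a single model}

The next argument is due to Golovach, Stamoulis, and Thilikos \cite{GST}. We repeat it because we need it for paths instead of concentric cycles.

\begin{lemma}\label{lem:comb}
For every $h$ there is a $w$ with the following property. Let $M$ be a subdivision of a graph $H'$ with at most $h$ edges, and let $B$ be a disjoint union of paths that avoids the branch vertices of $M$. Then $M\cup B$ contains a subdivision $M'$ of $H'$, with the same branch vertices, in which no $w$ disjoint paths without branch vertices all meet the same $w$ components of $B$.
\end{lemma}

\begin{proof}
Deleting the branch vertices from $M$ leaves a linkage $\mathcal L$. Among the linkages in $\mathcal L\cup B$ with the same ends, choose $\mathcal L'$ with the fewest edges outside $B$. Let $M'$ be the corresponding subdivision.

In $G_1=\mathcal L'\cup B$ the vertices outside $\mathcal L'$ have degree at most two. Suppress or delete them, and contract every maximal common subpath of $\mathcal L'$ and $B$. Call the result $G_2$. The inner vertices of these subpaths have degree two in $G_1$, so the treewidth of $G_1$ is at most twice that of $G_2$, plus two.

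The image of $\mathcal L'$ is vital in $G_2$. Indeed, any other linkage with the same ends misses one of its edges, and so lifts to a linkage with fewer edges outside $B$. By Proposition~\ref{prop:vital}, the treewidth of $G_1$ is bounded in terms of $h$. On the other hand, $w$ paths as in the statement would form with the $w$ components a bramble of order at least $w$ in $G_1$.
\end{proof}

\subsection{Packings in pictured graphs}

The first lemma superimposes drawings, as in the counterexamples of \cite{GM5}.

\begin{lemma}\label{lem:half}
If a system $\s$ supports $H$, then for every $k$ some graph of detail $O(k^2)$ pictured over $\s^k$ has a half-integral $H$-packing of size $k$.
\end{lemma}

\begin{proof}
Fix a pictured graph with an $H$-minor. Cover its pictures by a small disk around each non-root vertex, a half-disk around each stretch, and a thin band along each edge. Draw $k$ parallel lines in each band. Regard the disks and half-disks as convex. In each disk, join the $i$-th lines by straight segments to a new vertex. In each half-disk, join them in the same way to the appropriate roots of the $i$-th repeat of the letter.

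In general position none of the $k$ copies crosses itself, no point lies on three copies, and there are $O(k^2)$ crossings. Turn each crossing into a vertex and subdivide parallel edges. Give each copy its own copy of the loose part.
\end{proof}

The second lemma shows that if integral packings in pictured graphs are unbounded, then they grow linearly.

\begin{lemma}\label{lem:pump}
Let $\s$ be a system. Suppose that for every $N$ the graph $N\cdot H$ is a minor of a graph pictured over some $\s^m$. Then there is a constant $c$ such that, for every $k$, the graph $k\cdot H$ is a minor of a graph of detail at most $ck$ pictured over $\s^{ck}$.
\end{lemma}

\begin{proof}
Let $H_1,\dots,H_q$ be the components of $H$. Fix a pictured graph that contains, for each $i$, a huge number of connected $H_i$-hosts, all pairwise disjoint. Two hosts \emph{conflict} if they meet the same repeat of a letter. The conflict graph is a minor of the graph obtained by turning all letters into cliques. By Observation~\ref{obs:fill} it excludes a fixed clique as a minor, and hence a fixed clique and a fixed complete bipartite graph as subgraphs. By Ramsey's theorem we can keep arbitrarily many hosts for each $i$ so that no two of the kept hosts conflict.

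Fix $i$. If one of its hosts lies in the loose part, we repeat it in further copies of the loose part. Otherwise we may assume that all its hosts belong to one scheme. If many of them avoid all letters, then $H_i$ is planar by the additivity of Euler genus, and its copies can be drawn in any small disk. So assume that every host meets a letter.

A \emph{block} is an arc of a cuff that covers the stretches of all repeats of one letter of $\s$. We choose the blocks to be disjoint. For each host, take a regular neighbourhood $P$ of the union of its drawn part and the stretches of the letters it meets. These sets $P$ are connected, are pairwise disjoint (also for different $i$), and meet the cuffs only inside blocks. Let $\alpha(P)$ be the chord in the frontier of $P$ that starts at the first point of $P$ in some block.

Suppose that some $\alpha(P)$ cuts off a disk that meets the boundary in a subarc of this block. Then $P$ lies in that disk. So the host can be copied into arbitrarily small half-disks along the block.

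Otherwise, call two of the chords \emph{parallel} if they are the sides of a strip whose two ends each lie within a block. By Euler's formula, applied with a marked point between any two consecutive blocks, the disjoint chords $\alpha(P)$ fall into boundedly many parallel classes. So we find three parallel chords, with $\alpha(P_2)$ in the strip between $\alpha(P_1)$ and $\alpha(P_3)$. The set $P_2$ is connected and avoids the sides of this strip, so it lies in the strip. Any neighbourhood of $\alpha(P_2)$ contains $k$ disjoint strips parallel to $\alpha(P_2)$, and the host can be copied into each of them.

The chords used for different $i$ are disjoint, and the small disks and half-disks can be placed away from them. This gives $k$ copies of every $H_i$, all disjoint. Each copy uses a bounded number of letters, vertices, and edges.
\end{proof}

\section{The local structure theorem}\label{sec:local}

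This section proves the following statement.

\begin{theorem}\label{thm:local}
There is an absolute constant $\kappa_0$ such that for every non-null graph $H$ there are a constant $c$ and a finite set $\Sch_H$ of schemes supporting $H$ with the following property. Let $t,m\ge1$ and $\theta=c(t+m)^{\kappa_0}$. Let $G$ be a $K_t$-minor-free graph that is not $m$-rich for any member of $\Sch_H$, and let $W$ be a wall of order at least $\theta$ in $G$. Then there is a set $S$ of fewer than $\theta$ vertices such that the $W$-component of $G-S$ is $H$-minor-free.
\end{theorem}

\paragraph{The constants.}
There are finitely many graphs $H'$ such that a graph has an $H$-minor exactly when it contains a subdivision of one of them. Let $h$ bound $|V(H')|+2|E(H')|$ for all of them, and let $w\ge3$ be given by Lemma~\ref{lem:comb}. Let $\mathbb A$ be the set of letters with at most $h+w$ vertices. Let $L$ and $\Sch_H$ be given by Lemma~\ref{lem:higman}. All of these depend only on $H$.

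A quantity is \emph{moderate} if it is at most $c'(t+m)^{\kappa'}$, where $c'$ depends only on $H$ and $\kappa'$ is absolute. We apply Proposition~\ref{prop:lst} to $G$ and $W$. All vertex sets deleted below have moderate size, with a bound that does not depend on the order of $W'$. We choose this order to be moderate and larger than that bound, and then choose $\theta$ accordingly. We write $\beta(S)$ for the $W'$-component of $G-S$.

\subsection{Reducing the flaps}

Restrict the decomposition to the connected graph $\beta(A)$. We keep the name vortex for what remains of a vortex. Any other cell with non-empty interior is a \emph{flap}. A flap $c$ is \emph{small} if $\beta(A\cup\tilde c)$ is not contained in its interior. All flaps are small, because no cycle of $W'$ lies in one cell.

Consider all decompositions of $\beta(A)$ with the same vortices, only small flaps, and no larger Euler genus. Choose one that minimizes first the number of flaps with three nodes, then the number of flaps with two nodes, and then the Euler genus. Outside the vortices, we give every edge between two nodes a cell of its own. The following hold.
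\begin{enumerate}[label=(F\arabic*)]
\item The interior of every flap has a component adjacent to all nodes of the flap.
\item Let $\Delta$ be a closed disk, disjoint from the vortices, whose boundary meets the cells only in a set $Z$ of at most two nodes. If $\beta(A\cup Z)$ does not lie in $\Delta$, then every flap in $\Delta$ has at most $|Z|$ nodes.
\end{enumerate}
Indeed, a flap violating (F1) could be split into flaps with fewer nodes, and a disk violating (F2) could be made into a single flap.

In every flap, contract a component as in (F1) to one vertex, the \emph{centre} of the flap, and delete the rest of the interior. Call the resulting graph $G^\circ$. For a set $U$ of centres, $G^\circ[U]$ denotes the graph obtained in the same way, except that the flaps of $U$ are left untouched. \emph{Every $G^\circ[U]$ is a minor of $G$.} The \emph{shadow} of a vertex set is obtained by replacing each interior vertex of a flap by the centre of the flap.

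For $Z\subseteq V(G^\circ)$, let $\widehat Z$ be obtained from $A\cup Z$ by replacing each centre by its at most three neighbours. The shadow of $\beta(\widehat Z)$ is connected, and it avoids $Z$ because flaps are small. Let $\beta^\circ(Z)$ be the component of $G^\circ-Z$ containing it. Then $\beta^\circ(Z)$ shrinks as $Z$ grows. It always contains a vertex outside the vortices, since $\beta(\widehat Z)$ contains a row of $W'$.

\subsection{Cleaning the surface}

\paragraph{Charts.}
Put $d=f(t)+1$. A \emph{chart} consists of a set $X\subseteq V(G^\circ)$, a multigraph $\Gamma^+$ cellularly embedded in a closed connected surface $\Sigma$, and a non-empty set of vertices of $\Gamma^+$ called \emph{poles}. Each pole $p$ carries a subgraph $G_p$ of the union of the vortices. The graphs $G_p$ are disjoint and may be null. Each end of an edge at $p$ is either \emph{attached} to a vertex of $G_p$ or \emph{void}. Let $\Gamma$ be $\Gamma^+$ without its poles. We require the following.
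\begin{itemize}
\item If each pole $p$ is replaced by $G_p$, and the edges with a void end are dropped, then we obtain a union of components of $G^\circ-X$ that includes $\beta^\circ(X)$.
\item Each $G_p$ has a path decomposition of adhesion at most $d$ with one bag for each edge end at $p$, in their cyclic order. Each attached end is attached to a vertex of its bag.
\end{itemize}
To every corner at $p$ we assign the intersection of the bags on its two sides, except that the corner between the last and the first bag receives the empty set.

The \emph{initial chart} arises by drawing each centre in its flap and contracting each vortex to a pole. Bags are merged or duplicated to give one for each edge end. The embedding is cellular because the Euler genus was minimized. If there is no vortex, we put one vertex into $X$ and make it a pole with void ends.

\paragraph{The radial graph.}
Let $R$ be the radial multigraph of $\Gamma^+$. Its vertices are the vertices and faces of $\Gamma^+$, and its edges are the corners. Its faces are quadrangles, one around each edge of $\Gamma^+$. \emph{All distances are measured in $R$.}

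For a subgraph $Y\subseteq R$, let $X(Y)$ consist of the vertices of $\Gamma$ on $Y$ and the sets assigned to those corners at poles that belong to $Y$. Every vertex of $\Gamma$ outside $X(Y)$ lies in a face of $Y$. A vertex of $G_p-X(Y)$ is considered to lie in the face that contains the edge ends of its bags. Adjacent vertices then lie in the same face. So $\beta^\circ(X\cup X(Y))$ lies in a single face, the \emph{big face} of $Y$. The big face contains a vertex of $\Gamma$, and it shrinks as $Y$ grows.

\paragraph{Collapsing.}
Let $J$ be a cycle of $R$, a path of $R$ between two poles, or a vertex of $\Gamma$. To \emph{collapse} $J$, add $X(J)$ to $X$, cut $\Sigma$ along $J$, keep only the big face, and contract each of its boundary circles to a new pole. Edge ends at deleted vertices become void. If $p$ is a pole on $J$, then $G_p-X(J)$ falls into mutually non-adjacent pieces, one between any two consecutive corners of $J$ at $p$. Each new pole receives the pieces around it, with their path decompositions concatenated.

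The result is again a chart, and an orientation of $\Sigma$ is inherited. A closed disk without poles in the new chart is such a disk in the old one. The distance from a surviving vertex of $\Gamma$ to the nearest pole does not increase.

A chart is \emph{$\rho$-clean} if the following hold.
\begin{enumerate}[label=(C\arabic*)]
\item Distinct poles are at distance more than $3\rho$.
\item Let $J$ be a cycle of $R$ that has at most $\rho$ edges, or has at most $3\rho$ edges and no pole. Then $J$ bounds a closed disk $\ins(J)$, its \emph{inside}, whose interior contains no pole and is not the big face of $J$.
\end{enumerate}
The \emph{potential} $\Phi$ of a chart is twice its Euler genus plus its number of poles.

\begin{lemma}\label{lem:clean}
A chart can be made $\rho$-clean by at most $(\Phi+1)^2$ collapses of paths and cycles with at most $3\rho$ edges, without increasing $\Phi$.
\end{lemma}

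\begin{proof}
Collapsing a shortest path between two poles decreases $\Phi$. So does collapsing a non-separating cycle: a one-sided cycle lowers the Euler genus by one and creates one pole, and a two-sided cycle lowers it by two and creates two.

Now let $J$ be a separating cycle that violates (C2). If the closure of the discarded side has Euler genus $g'$ and contains $b'$ poles, then collapsing $J$ changes $\Phi$ by $1-2g'-b'$. This is negative unless $J$ has no pole and the discarded side is a disk containing exactly one pole. In that case we call $J$ a \emph{tube} at this pole, and $\Phi$ does not change.

When we collapse a tube, we choose one whose disk is maximal. Then the new pole has no tube, and no tube is created at another pole. So at most $\Phi$ tubes are collapsed between two steps that decrease $\Phi$.
\end{proof}

\subsection{Nests and sectors}

Consider a $\rho$-clean chart, a pole $p$, and a breadth-first search tree $T$ of $R$ rooted at $p$. Put $s=\lfloor\rho/4\rfloor$. We first construct concentric cycles around $p$, much as in \cite[Section 5.5]{MT}.

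\begin{lemma}\label{lem:nest}
There are disjoint cycles $C_1,\dots,C_s$ of $\Gamma$ that bound closed disks $D_1\subseteq\dots\subseteq D_s$ such that the vertices of $C_j$ are at distance $2j$ from $p$, and $D_j$ contains all vertices at distance at most $2j$ from $p$. The disks of distinct poles are disjoint.
\end{lemma}

\begin{proof}
Let $R_j$ be the subgraph of $R$ induced by the vertices at distance at most $2j$ from $p$. Every edge of $R_j$ outside $T$ has a fundamental cycle with at most $\rho$ edges, and so has an inside. Contracting $T\cap R_j$ turns these cycles into loops that share a single point. Hence two insides are nested, or have disjoint interiors, or cover $\Sigma$. The last case is impossible, since the big face of the union of the two cycles avoids both insides.

So the union $\Pi_j$ of $T\cap R_j$ and all the insides is contractible. It contains no pole other than $p$, and its complement $F_j$ is a face of $R_j$. We also have the following.
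\begin{quote}
$(*)$ If $Y\subseteq R_j$ consists of at most four paths of $T$ starting at $p$ and at most four further edges between their vertices, then the big face of $Y$ contains $F_j$.
\end{quote}
Indeed, by the same reasoning, all faces of $Y$ but one lie in insides of fundamental cycles, and the remaining face contains $F_j$. As a big face contains a vertex of $\Gamma$, it follows from $(*)$ that $F_j$ is not a quadrangle of $R$.

A quadrangle incident with a vertex at distance at most $2j-2$ is a face of $R_j$. Therefore the boundary walk of $F_j$ alternates between vertices of $\Gamma$ at distance $2j$ and faces of $\Gamma^+$ at distance $2j-1$. No such vertex $v$ is repeated: it is a leaf of $T\cap R_j$, so $\Pi_j-v$ is connected.

If $v,\phi,v'$ are consecutive on the walk and $\phi$ is a face, then all edges of $R$ at $\phi$ belong to $R_j$. So $v,\phi,v'$ lie on a quadrangle around an edge $vv'$ of $\Gamma$. Since $\Gamma$ is simple and $F_j$ is not a quadrangle, these edges form a cycle $C_j$. It bounds the disk $D_j$ formed by $\Pi_j$ and the triangles $v\phi v'$. The disks are nested because the sets $\Pi_j$ are. The disks of two poles have disjoint boundaries by (C1), and neither contains the other pole. If one contained the boundary of the other, a path from that boundary to its own pole would have to leave it, contrary to (C1). So they are disjoint.
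\end{proof}

\paragraph{Sectors.}
List the vertices of $C_s$ as $v_0,v_1,\dots,v_n=v_0$, in the positive direction if $\Sigma$ is oriented. Let $T_i$ be the path of $T$ from $p$ to $v_i$, and put $Q_i=X(T_i)$. The paths $T_i$ do not cross each other, and each meets each $C_j$ once. We draw them slightly apart, as curves that meet only in $p$ and cut $D_s$ into wedges.

For $0\le x<y\le n$, the \emph{sector} $(x,y)$ is the wedge between the $x$-th and the $y$-th curve. Its \emph{vertices} are the vertices of $\Gamma$ and $G_p$ that lie in it and are not in $Q_x\cup Q_y$. Those on $C_j$ form a subpath of $C_j$, possibly empty. The sector is \emph{thin} if $y=x+1$.

\begin{lemma}\label{lem:thin}
\begin{enumerate}[label=(\roman*)]
\item A thin sector $(x,x+1)$ contains no vertex of $\beta^\circ(X\cup Q_x\cup Q_{x+1})$.
\item For every set $Z$ of moderate size, $\beta^\circ(X\cup Z)$ has a vertex that is neither in $G_p$ nor in the interior of $D_s$.
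\end{enumerate}
\end{lemma}

\begin{proof}
The vertices of a thin sector form a union of components of $G^\circ-(X\cup Q_x\cup Q_{x+1})$. Let $\phi$ be the face between $v_x$ and $v_{x+1}$ on the boundary walk of $F_s$. Let $Y$ consist of the paths of $T$ to $v_x$, $\phi$, $v_{x+1}$ and the two edges of the walk at $\phi$. Then $Y$ separates the vertices of the sector from $F_s$, and (i) follows from $(*)$.

Suppose that (ii) fails. For $0<i<n$, the component $\beta^\circ(X\cup Z\cup Q_0\cup Q_i)$ then lies in the sector $(0,i)$ or in the sector $(i,n)$. For $i=0$ it lies in $(i,n)$, and for $i=n$ it lies in $(0,i)$. Take an $i$ such that it lies in $(i,n)$ for $i$, and in $(0,i+1)$ for $i+1$. Then $\beta^\circ(X\cup Z\cup Q_0\cup Q_i\cup Q_{i+1})$ lies in the thin sector $(i,i+1)$, contrary to (i).
\end{proof}

\subsection{Finding sites}

For $\gamma\in\mathbb A$, let $V_\gamma$ be the set of centres in $\Gamma$ whose flap contains a subdivision of $\gamma$ with its roots at nodes of the flap. If $\Sigma$ is oriented, the roots must appear in the positive order around the flap. The sets $V_\gamma$ and the set $V(\Gamma)$ are the \emph{colours}. There are $\chi=|\mathbb A|+1$ colours. They can only shrink under collapses, also when the surface becomes orientable.

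A vertex $x$ of $\Gamma$ is \emph{$r$-shielded} if $x\notin\beta^\circ(X\cup Z)$ for some set $Z$ of at most $r+2d$ vertices, where every vertex of $Z$ in $\Gamma$ is within distance $2r$ of a pole. A shielded vertex remains shielded under collapses as long as it survives.

\begin{observation}\label{obs:shield}
In a $\rho$-clean chart with $r<s$, every $r$-shielded vertex lies in the interior of the disk $D_{r+1}$ of some pole.
\end{observation}

\begin{proof}
The part of $\Gamma$ outside the interiors of these disks is connected and avoids $Z$. It meets $\beta^\circ(X\cup Z)$ by Lemma~\ref{lem:thin}(ii), so it is contained in $\beta^\circ(X\cup Z)$.
\end{proof}

A pole is a \emph{site} of a colour $V$ if it was created by collapsing a vertex $x\in V$, or a cycle $J$ without poles such that the interior of $\ins(J)$ contains a vertex $x\in V$.

\begin{lemma}\label{lem:onesite}
Suppose that in a $\rho$-clean chart some $x\in V$ is not $3\rho$-shielded. Then one collapse, which involves no existing pole, creates a site of colour $V$ and leaves the chart $\rho$-clean.
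\end{lemma}

\begin{proof}
Among the cycles of $R$ with no pole and at most $3\rho$ edges that have $x$ in the interior of their inside, choose $J$ with $\ins(J)$ maximal. If there is no such cycle, let $J=\ins(J)=\{x\}$. Then $J$ is at distance more than $3\rho$ from every pole, since otherwise $X(J)$ would shield $x$. Collapse $J$ to a pole $p'$. Condition (C1) still holds.

Let $J'$ be a cycle of the new radial graph to which (C2) applies. Suppose first that it avoids $p'$. Then it is a cycle of the old radial graph, and $x$ is not in the interior of $\ins(J')$. This follows from the choice of $J$ if $J'$ has no pole. If $J'$ has a pole, it follows because $X(J')$ would otherwise shield $x$. So $\ins(J')$ survives the collapse and is as required.

Suppose now that $J'$ contains $p'$. By (C1) it contains no other pole. It comes from a path or cycle with at most $\rho$ edges whose ends lie on $J$. Close this up by a shortest path in $J$. We obtain a cycle $J''$ with no pole and at most $\rho+3\rho/2$ edges. By the choice of $J$, the interior of $\ins(J'')$ avoids $\ins(J)$. So $\ins(J'')$ becomes the required disk bounded by $J'$.
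\end{proof}

We now fix the remaining parameters. With $\Phi_0$ the potential of the initial chart, put
\begin{gather*}
\lambda=Lm+L+m,\qquad \Phi_1=\Phi_0+(\chi+1)\chi\lambda,\qquad u=\max\{m,\,u_0(2m+\Phi_1)\},\\
\ell=(Lw+1)m+2w,\qquad \rho_0=100\big((h+1)(\ell+1)+5u+m\big).
\end{gather*}
All of them are moderate.

\begin{lemma}\label{lem:sites}
For some $\rho=100^i\rho_0$ with $i\le\chi$, there is a $\rho$-clean chart with $|X|$ moderate and $\Phi\le\Phi_1$ in which the following holds for $r=3\rho/100$. Each colour has $\lambda$ sites, or all its vertices are $r$-shielded. The colour $V(\Gamma)$ has $\lambda$ sites.
\end{lemma}

\begin{proof}
We proceed in stages $i=0,1,\dots$, with $\rho_i=100^i\rho_0$. Initially no colour is \emph{exhausted}. In stage $i$ we first make the chart $\rho_i$-clean by Lemma~\ref{lem:clean}. Then we try to add $\lambda$ new sites for each unexhausted colour by Lemma~\ref{lem:onesite}. If we succeed, we stop. Otherwise all vertices of some unexhausted colour are $3\rho_i$-shielded. We declare that colour exhausted and start the next stage.

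The colour $V(\Gamma)$ is never exhausted. If it were, then after the next cleaning the vertices of a cycle $C_{r+1}$ would contradict Observation~\ref{obs:shield}. Hence we stop after at most $\chi+1$ stages. Each site raises $\Phi$ by one, so $\Phi\le\Phi_1$ throughout. There are moderately many collapses, and each deletes moderately many vertices.
\end{proof}

This chart is fixed from now on. It has at least two poles, and $s-r\ge(h+1)(\ell+1)+5u+m$.

\subsection{Killing rare words}

We regard a subgraph of $G^\circ[U]$ as drawn in $\Sigma$, with the interior of each flap of $U$ placed at its centre and each $G_p$ placed at $p$.

An \emph{arch} of a sector is an arc across its wedge, from one side to the other, that avoids the pole. The part of the wedge at the pole is \emph{below} the arch, and the other part is \emph{above} it. For $j\le s-m$, a \emph{$j$-copy} of a letter $\gamma$ in a sector consists of
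\begin{itemize}
\item an arch contained in $D_j$;
\item a subdivision of $\gamma$ in some $G^\circ[U]$ that lies strictly below the arch, except that its roots are vertices of $\Gamma$ lying on the arch in their order;
\item disjoint paths of $\Gamma$ in $D_{j+m}$, the \emph{rails}, one from each root to $C_{j+m}$, that lie strictly above the arch except for their roots.
\end{itemize}
The shadow of the subdivision and the rails may use only vertices of the sector.

Let $\gamma_1\cdots\gamma_l$ be a word over $\mathbb A$ with $l\le L$. It is \emph{$j$-abundant} at $p$ if the $lm$ letters of $\gamma_1^m\cdots\gamma_l^m$ have $j$-copies in sectors $(x_1,y_1),\dots,(x_{lm},y_{lm})$, respectively, where $y_i\le x_{i+1}$ for all $i$.

Given $I\subseteq\{0,\dots,n\}$, an \emph{$I$-sector} is a sector $(x,y)$ where $x$ and $y$ are consecutive elements of $I$.

\begin{lemma}\label{lem:kill}
Each pole $p$ has a set $I_p\supseteq\{0,n\}$ of moderate size with the following property. If the letters of a word over $\mathbb A$ of length at most $L$ have $j$-copies, in order, in distinct non-thin $I_p$-sectors, then the word is $j$-abundant at $p$.
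\end{lemma}

\begin{proof}
Do the following for each $j$ and each word $\gamma_1\cdots\gamma_l$ with $l\le L$ that is not $j$-abundant. Put $y_0=0$. For $i=1,2,\dots$, let $y_i$ be minimal such that some sector $(x,y_i)$ with $x\ge y_{i-1}$ has a $j$-copy of the $i$-th letter of $\gamma_1^m\cdots\gamma_l^m$. This process gets stuck before $y_{lm}$ is defined. Put all the numbers $y_i$ and $y_i-1$ with $i\geq 1$ into $I_p$. Altogether $I_p$ has moderate size.

Let $(x,y)$ be a non-thin $I_p$-sector with $x\ge y_{i-1}$ that has a $j$-copy of the $i$-th letter. Then $y_i$ is defined and $y_i\le y$. In fact $y_i\le x$, for otherwise $y=y_i$ and $x=y_i-1$, and the sector would be thin. If the word had copies as in the statement, repeating this step would show that the sector of $\gamma_a$ starts at or after $y_{am}$, for $a=1,\dots,l$. Then $y_{lm}$ would be defined, a contradiction.
\end{proof}

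Let $X^*$ be the union of $X$ and of all sets $Q_i$, over all poles $p$ and all $i\in I_p$. Put $S=\widehat{X^*}$. This set has moderate size. We shall show that it satisfies Theorem~\ref{thm:local}.

\subsection{From a model to a scheme}

\begin{lemma}\label{lem:read}
Suppose that $\beta(S)$ has an $H$-minor. Then some scheme on $\Sigma$, with at most $L$ letters, all in $\mathbb A$, supports $H$ and has only words of the following two kinds:
\begin{enumerate}[label=(\alph*)]
\item a word that is $j$-abundant at a pole for some $j\le s-5u$, with distinct poles for distinct words;
\item a single letter $\gamma$ such that $V_\gamma$ has $\lambda$ sites.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a subdivision $M$ in $\beta(S)$ of one of the graphs $H'$. Let $U$ be the set of centres of the flaps whose interior contains a branch vertex or a neighbour in $M$ of a branch vertex. In any other flap, the edges of $M$ form at most one path between two nodes. We replace that path by the path through the centre. Now $M\subseteq G^\circ[U]$, and its shadow lies in $\beta^\circ(X^*)$. Call the vertices in the shadow of the branch vertices, and the members of $U$, \emph{special}. There are at most $h$ special vertices.

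\smallskip\noindent\emph{Step 1: rerouting.}
For each pole choose $a>r$ with $a+\ell\le r+(h+1)(\ell+1)$ such that the closed annulus between $C_a$ and $C_{a+\ell}$ contains no special vertex. Let $B$ be the union of $(C_a\cup\dots\cup C_{a+\ell})-X^*$ over all poles. This is a disjoint union of paths, because $Q_0$ meets every $C_j$. Let $M'$ be given by Lemma~\ref{lem:comb}.

The shadow of $M'$ avoids $X^*$, and every component of $M'$ has a branch vertex. So this shadow lies in $\beta^\circ(X^*)$. By Lemma~\ref{lem:thin}(i), it avoids all thin $I_p$-sectors. Within one $I_p$-sector, the vertices of each of $C_a,\dots,C_{a+\ell}$ lie in a single component of $B$. Hence, inside the annulus and within one $I_p$-sector, fewer than $w$ disjoint paths of $M'$ can meet any given $w$ consecutive cycles.

\smallskip\noindent\emph{Step 2: a scheme with many letters.}
By Menger's theorem, each $I_p$-sector has an arch between $C_{a+\ell-w+1}$ and $C_{a+\ell}$ that meets $M'$ in fewer than $w$ points, all of them vertices. Call it the \emph{upper arch}. Take the part of $M'$ on or below it, make the vertices on the arch its roots, and suppress all vertices other than roots and branch vertices. Unless it is null, the result is a letter of $\mathbb A$. It is a simple graph because $H'$ is. The letters of the $I_p$-sectors, in order, form the word of $p$, which we omit if it is empty.

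Let $x\in U$ lie below no upper arch. The part of $M'$ in its flap gives in the same way a letter $\gamma$ with at most three roots, and $x\in V_\gamma$. The vertex $x$ lies outside all disks $D_{r+1}$, so it is not $r$-shielded. By Lemma~\ref{lem:sites}, $V_\gamma$ has $\lambda$ sites. We take $\gamma$ as a word of length one.

At each pole, join the upper arches along the sides of the sectors into a closed curve, and remove the open disk it bounds. Remove also a small disk around each centre $x$ as above, and join the roots of its letter to the corresponding nodes by new edges. The rest of $M'$ is drawn in the remaining surface. So we have a scheme that supports $H$. By Lemma~\ref{lem:higman}(i), we may delete all but at most $L$ of its letters so that it still supports $H$.

\smallskip\noindent\emph{Step 3: finding rails.}
Consider a pole, and the at most $L$ sectors at this pole whose letters were kept. For such a sector $\xi$ and $a+w\le j\le a+\ell-w$, let $g_\xi(j)$ be the maximum number of disjoint paths of $M'$ from $C_a$ to $C_j$ that lie in $\xi$ between these two cycles. The function $g_\xi$ is non-increasing, and its values are less than $w$. So among the $Lw+1$ values $j=a+w+im$ with $0\le i\le Lw$ there is one with $g_\xi(j)=g_\xi(j+m)$ for all the kept sectors $\xi$. Note that $j\le s-5u$.

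By Menger's theorem, $\xi$ has a \emph{lower arch} between $C_a$ and $C_j$ that meets $M'$ in exactly $g_\xi(j)$ points, all vertices. As in Step~2, it defines a letter $\gamma_\xi\in\mathbb A$ or the null graph. Take $g_\xi(j+m)$ disjoint paths of $M'$ in $\xi$ from $C_a$ to $C_{j+m}$, between these cycles. Each contains exactly one vertex of the lower arch, and together they contain all of them. Their parts above the lower arch are rails. So $\gamma_\xi$ has a $j$-copy in $\xi$.

There is no special vertex between the lower and the upper arch, so $M'$ is drawn there without crossings. Replace each kept letter at a pole by $\gamma_\xi$, omitting null graphs, and move the part of $M'$ between the two arches into the picture. The scheme still supports $H$. By Lemma~\ref{lem:kill}, the new word at the pole is $j$-abundant.
\end{proof}

\subsection{From a scheme to minors}

\begin{lemma}\label{lem:realize}
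The graph $G$ is $m$-rich for every scheme $\s$ as in Lemma~\ref{lem:read}.
\end{lemma}

\begin{proof}
Fix a picture of detail at most $m$ over $\s^m$. We give \emph{roles} to distinct poles. Each word of kind (a) keeps its pole and its value $j$. Each of the $m$ repeats of a letter $\gamma$ of kind (b) receives a site of colour $V_\gamma$. Each vertex of the picture receives a site of colour $V(\Gamma)$. The choice of $\lambda$ makes this possible. For all poles other than those of the words of kind (a), we put $j=1$.

\smallskip\noindent\emph{Step 1: letters with rails.}
At the pole of a word of kind (a), take the $j$-copies given by abundance, and join their arches into a simple closed curve around the pole within $D_j$. The copies are disjoint. Their letters lie inside the curve, their roots lie on it in the right order, and their rails lie outside it.

At a site used for a letter $\gamma$, undo the collapse that created it. Then $D_s$ becomes a disk without poles of the initial chart, and $D_1$ contains a centre $x\in V_\gamma$ and its $i\le3$ nodes. We claim that there are $i$ disjoint paths in $D_{m+1}$ from these nodes to $C_{m+1}$ that avoid $x$.

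If not, Menger's theorem gives a normal simple closed curve around $x$ with fewer than $i$ vertices. If the curve passes through a centre, then at most one edge of that centre lies on one of its two sides. We push the curve off the centre to this side, through at most one node. After passing to a simple closed subcurve around $x$, we obtain a disk in $D_{m+2}$ that contains the flap of $x$ and whose boundary meets the cells in a set $Z$ of fewer than $i$ nodes. By Lemma~\ref{lem:thin}(ii), $\beta(A\cup Z)$ does not lie in this disk. This contradicts (F2) and proves the claim.

So the flap of $x$ contains a subdivision of $\gamma$, and its roots have rails to $C_{j+m}$ that avoid the other nodes of the flap. The boundary of the flap is the closed curve carrying these roots.

\smallskip\noindent\emph{Step 2: necks.}
In the chart of Lemma~\ref{lem:sites}, consider a normal simple closed curve that avoids the poles and has at most $u\le\rho$ vertices. It traces a closed walk in $R$ with at most $2\rho$ edges. By (C2), this walk is contractible in the complement of the poles. Hence
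\begin{equation}\label{eq:thick}
\text{such a curve bounds a disk that contains no pole.}
\end{equation}
In particular it does not separate two poles. As there are at least two poles, at each pole there are more than $u$ disjoint paths across the annulus between $C_{j+1}$ and $C_{j+5u}$.

Delete edges lying between $C_{j+2u}$ and $C_{j+2u+1}$, one at a time, until the maximum number of such paths is exactly $u$. Fix $u$ such paths, the \emph{spokes}. By Menger's theorem there is a simple closed curve around the pole, the \emph{neck}, that is normal for the remaining graph and has $u$ vertices, one on each spoke. By \eqref{eq:thick} the neck crosses a deleted edge. As it has only $u$ vertices, it lies strictly between $C_{j+u}$ and $C_{j+3u+1}$.

Let $\Sigma'$ be obtained from $\Sigma$ by removing the open disks bounded by the necks. Let $\Gamma'$ be the part of the remaining graph drawn in $\Sigma'$. We check (R1) and (R2) for a normal curve in $\Sigma'$ with fewer than $u$ vertices.

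If the curve meets no disk $D_{j+3u+1}$, then it is closed and \eqref{eq:thick} gives (R1). Otherwise it stays in the annulus between one neck and the corresponding cycle $C_{j+5u}$, which is crossed by the outer halves of the $u$ spokes. A closed curve misses one of them, so it bounds a disk. A chord has both ends on the neck and cuts off a disk of the annulus. Every spoke that starts strictly between the ends of the chord, on the boundary of that disk, must meet the interior of the chord. This gives (R2).

So Lemma~\ref{lem:route} applies with $n=2m$ and provides $2m$ terminals on each neck.

\smallskip\noindent\emph{Step 3: linking to the necks.}
At a pole that carries letters, the picture uses some number $n'\le m$ of roots. Choose $n'$ terminals on the neck. Consider the union of the rails of these roots, the cycles $C_{j+1},\dots,C_{j+m}$, and the inner halves of the spokes through the chosen terminals. Any set of fewer than $n'$ vertices misses one rail, one cycle, and one half-spoke, and the cycle meets both of the others. By Menger's theorem, the roots are joined to the chosen terminals by disjoint paths in this union. These paths lie in the annulus between the curve of Step~1 and the neck. So they preserve the cyclic order of the roots, and they avoid the letters except at the roots.

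At a site that represents a vertex of the picture, the cycle $C_{j+1}$ and the inner halves of the spokes form a connected subgraph that contains all terminals of the neck.

\smallskip\noindent\emph{Step 4: assembling the minor.}
Modify the picture as follows. For each root that it uses, add an edge from the root to a new vertex that takes over all picture edges at that root. We represent the new vertex by the site given to that root as a vertex of the picture. Replace the hole of each word of kind (b) by $m$ holes, one for each repeat. Replace each non-root vertex by a small hole, and add a small hole for each pole without a role.

We obtain at most $2m$ disjoint chords in a surface homeomorphic to $\Sigma'$. There is a homeomorphism onto $\Sigma'$ that matches the cuffs according to their roles, sends each used root to the terminal linked to it in Step~3, and sends all other ends of chords to terminals. Indeed, homeomorphisms can permute and rotate the cuffs freely. In the non-orientable case they can also reverse single cuffs, and in the orientable case all our cyclic orders are positive.

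Lemma~\ref{lem:route} turns the images of the chords into disjoint paths of $\Gamma'$. Together with the subgraphs from Steps~1 and~3, they show that the pictured graph is a minor of some $G^\circ[U]$, and hence of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The set $S$ has moderate size, and $\beta(S)$ is the $W$-component of $G-S$. If $\beta(S)$ had an $H$-minor, then by Lemmata~\ref{lem:read} and~\ref{lem:realize} the graph $G$ would be $m$-rich for a scheme with letters in $\mathbb A$ that supports $H$. By Lemma~\ref{lem:higman}(ii) it would be $m$-rich for a member of $\Sch_H$, contrary to the assumption.
\end{proof}

\section{The global structure theorem}\label{sec:global}

We now pass from walls to the whole graph. As in \cite{GM5,Del,Obs}, we use balanced separators and then pack subtrees of a tree decomposition. Some care is needed to keep the exponent independent of the number of components of $H$.

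\subsection{From local to global}

A \emph{decomposition with pieces} of $G$ is a tree decomposition together with a family of connected vertex sets, the \emph{pieces}. Each piece is contained in one bag and meets no other bag, and each bag contains at most one piece. The \emph{core} of a bag is the bag without its piece. The \emph{width} is the maximum size of a core. Note that all neighbours of a piece lie in the core of its bag.

\begin{lemma}\label{lem:tree}
A $K_t$-minor-free graph $G$ that is not $m$-rich for any member of $\Sch_H$ has a decomposition of moderate width whose pieces are $H$-minor-free.
\end{lemma}

\begin{proof}
Take $\theta$ from Theorem~\ref{thm:local}, and a moderate integer $\eta\ge\theta$ for which Proposition~\ref{prop:wall} gives walls of order at least $\theta$. We show by induction on $|V(G)|$ that, for every set $Y$ of at most $3\eta+1$ vertices, there is such a decomposition of width at most $4\eta+1$ in which some core contains $Y$. The hypothesis passes to subgraphs. We may assume that $|V(G)|>4\eta+1$ and $|Y|=3\eta+1$.

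There is a set $S$ of at most $\eta$ vertices such that every component of $G-S$ has at most $2\eta$ vertices of $Y$ or is $H$-minor-free. If the hypothesis of Proposition~\ref{prop:wall} fails, this is immediate. Otherwise it follows by applying Theorem~\ref{thm:local} to the wall that the proposition provides.

Start with the bag $Y\cup S$. For a component $C$ of $G-S$ with at most $2\eta$ vertices of $Y$, attach the decomposition given by induction for $G[C\cup S]$ and the set $(Y\cap C)\cup S$. This graph is smaller than $G$, because it misses a vertex of $Y$. For any other component $C$, make each component $P$ of $C-Y$ a piece, and attach the bag $P\cup Y\cup S$.
\end{proof}

\subsection{From connected to disconnected}

Let $H_1,\dots,H_q$ be the components of $H$. A \emph{part} of $H$ is a non-null union of components.

\begin{theorem}\label{thm:global}
There is an absolute constant $\kappa_1$ such that for every non-null graph $H$ there are a constant $c$ and a finite set $\Sch^*_H$ of systems supporting $H$ with the following property. For all $t,m\ge1$, every $K_t$-minor-free graph $G$ is $m$-rich for a member of $\Sch^*_H$ or has an $H$-cover of size at most $c(t+m)^{\kappa_1}$.
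\end{theorem}

\begin{proof}
Let $\Sch_H^*$ consist of the systems obtained as follows. Distribute the components of $H$ among parts $J_1,\dots,J_l$ and a possibly null remainder. Take one scheme from each $\Sch_{J_i}$, and let the remainder be the loose part.

Call a connected graph \emph{saturated} if, for each part $J$ of $H$ that is a minor of it, it is $m$-rich for a member of $\Sch_J$. Let $\omega$ be the largest width given by Lemma~\ref{lem:tree} for a part of $H$.

We claim that a connected $K_t$-minor-free graph with at most $i$ parts as minors has a decomposition of width at most $i\omega$ whose pieces are saturated. If the graph is saturated, take it as a single piece. Otherwise apply Lemma~\ref{lem:tree} to a part $J$ that shows it is not. Each resulting piece has fewer parts as minors. Replace it by the decomposition given by induction, and add the core of its bag to all the new bags. This proves the claim. So $G$ has a decomposition of width at most $2^q\omega$ with saturated pieces.

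The bags that meet a connected subgraph form a subtree. Call $H_i$ \emph{frequent} if there are $qm+q$ connected $H_i$-hosts whose subtrees are disjoint. If $H_i$ is not frequent, then fewer than $qm+q$ nodes meet the subtrees of all connected $H_i$-hosts. Let $S$ be the union of the cores at these nodes, over all $H_i$ that are not frequent. Its size is moderate.

Suppose that $G-S$ contains disjoint connected hosts $M_1,\dots,M_q$ of $H_1,\dots,H_q$. If $H_i$ is not frequent, then $M_i$ meets one of the chosen bags but not its core, so it lies in the piece of that bag. Let $P_1,\dots,P_l$ be the pieces that occur in this way. Let $J_a$ be the union of the non-frequent components whose hosts lie in $P_a$. By saturation, $G[P_a]$ is $m$-rich for a member of $\Sch_{J_a}$.

Each frequent $H_i$ has $qm$ disjoint subtrees that avoid the nodes of $P_1,\dots,P_l$. From these we can select $m$ for each frequent $H_i$ so that all selected subtrees are disjoint \cite{GM5}. To do so, root the tree. Repeatedly select, from the families that still need a subtree, one whose top node is deepest, and discard the subtrees of those families that meet it. Each family loses at most one member in each step.

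The selected hosts are disjoint from each other and from $P_1,\dots,P_l$. So $G$ is $m$-rich for a member of $\Sch^*_H$ whose loose part is the union of the frequent components.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

Let $\kappa=2\kappa_1$. Let $\Sch_\Z$ be the union of the sets $\Sch_H^*$ for $H\in\Z$, and let $h_\Z$ be the largest order of a member of $\Z$. A graph with no $\Z$-packing of size $k$ is $K_{kh_\Z}$-minor-free. Applying Theorem~\ref{thm:global} to each $H\in\Z$, we obtain a constant $c_0$ for which the following holds.
\begin{quote}
$(\dagger)$ If $G$ has no $\Z$-packing of size $k$ and is not $m$-rich for any member of $\Sch_\Z$, then $\cover_\Z(G)\le c_0(k+m)^{\kappa_1}$.
\end{quote}
For $\s\in\Sch_\Z$, let $\mathcal C(\s)$ be the class of all minors of graphs pictured over some $\s^m$. By Lemma~\ref{lem:half}, $\cover_\Z$ is unbounded on $\mathcal C(\s)$. Call $\s$ \emph{integral} if $\pack_\Z$ is unbounded on $\mathcal C(\s)$ as well. As $\Z$ and $\Sch_\Z$ are finite, Lemma~\ref{lem:pump} gives a constant $c_1$ such that every graph that is $c_1k$-rich for an integral $\s$ has a $\Z$-packing of size $k$.

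Theorems~\ref{thm:half} and~\ref{thm:int} are trivial when the packing number is zero, so we assume that it is positive.

\subsection{Proof of Theorems~\ref{thm:half} and~\ref{thm:int}}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Let $k=\hpack_\Z(G)+1$. By Lemma~\ref{lem:half}, there is an $m=O(k^2)$ such that $G$ is not $m$-rich for any member of $\Sch_\Z$. Now apply $(\dagger)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
If $\s\in\Sch_\Z$ is not integral, then $\Z$ does not have the Erd\H{o}s-P\'osa property in $\mathcal C(\s)$. So some graph pictured over a power of $\s$ is not in $\G$. Hence there is a constant $m_0$ such that no member of $\G$ is $m_0$-rich for a non-integral $\s\in\Sch_\Z$. Given $G\in\G$, apply $(\dagger)$ with $k=\pack_\Z(G)+1$ and $m=\max\{m_0,c_1k\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dyck}}

\begin{lemma}\label{lem:surface}
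Let $\Z\in\mathbb H^-$. If $\s\in\Sch_\Z$ is not integral, then some member of $\Z$ embeds in the surface of one of the schemes of $\s$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:del}, there is a $\Sigma\in\sobs(\mathbb S_\Z)$ such that $\mathcal C(\s)$ contains every $\mathscr D_t^\Sigma$, and hence every graph embeddable in $\Sigma$. Some $H\in\Z$ embeds in $\Sigma$, and $\Sigma$ is not the sphere.

Fix a quadrangulation of $\Sigma$ in which two faces that share an edge share nothing else. Let $\Omega_n$ be obtained by replacing each face by an $(n\times n)$-grid. This graph is connected. So for large $n$ it is a minor of a graph pictured over a power of a single scheme of $\s$. Mark a vertex of $\Omega_n$ if its branch set meets a letter.

We claim that the number of marked vertices is bounded independently of $n$. For every $a$ there is a $c$ such that a square grid with $c$ marked vertices at distance at least $c$ from its perimeter has an $(a\times a)$-grid minor with a marked vertex in every branch set \cite{DFHT}. For large $a$, Observation~\ref{obs:fill} forbids such a minor if all these marks come from the same cuff. Now all but boundedly many vertices of $\Omega_n$ lie at distance at least $c$ from the perimeter in one of boundedly many square subgrids, namely one for each face and one across each edge of the quadrangulation. The claim follows.

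After the marked vertices are deleted, the representativity of $\Omega_n$ still tends to infinity with $n$. Every graph of sufficiently large representativity in $\Sigma$ has an $H$-minor \cite{GM7}. So $H$ is a minor of the picture, which is drawn in the surface of the scheme.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyck}]
Let $\s\in\Sch_\Z$ be non-integral. By Lemma~\ref{lem:surface}, one of its surfaces is not in $\mathbb S_\Z$. This surface arises from some $\Sigma\in\sobs(\mathbb S_\Z)$ by adding handles and cross-caps. So $\mathscr D^\Sigma_t$ can be drawn in it, as a picture of detail $O(t^2)$.

Consequently there is an $m=O(k+t^2)$ such that every graph that is $m$-rich for a member of $\Sch_\Z$ has one of the first two outcomes of the theorem. If neither of them occurs, then $(\dagger)$ gives a cover of size $O((k+t)^{2\kappa_1})$.
\end{proof}

\section{Conclusion and open problems}\label{sec:concl}

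We have shown that the Erd\H{o}s-P\'osa dualities for minors, both the half-integral one and the integral ones in minor-closed classes, have polynomial gaps of uniformly bounded degree. Three questions remain.

\paragraph{The optimal gap.}
The construction of Erd\H{o}s and P\'osa shows that the half-integral gap is $\Omega(k\log k)$ already for $H=K_3$. Is it $O_H(k\log k)$ for every $H$? Is the gap in Theorem~\ref{thm:int} linear whenever $\G$ excludes some graph?

\paragraph{Explicit constants and algorithms.}
Lemma~\ref{lem:higman} gives no bound on $L$. An explicit bound would be a first step towards algorithms that find the packings and covers of our theorems in polynomial time.

\paragraph{Topological minors.}
Liu's theorem \cite{Liu} also holds for subdivisions. Our proof uses that a large clique minor contains a large packing, which fails in that setting. Is the gap still polynomial?

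\end{document}
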